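# Directed Feedback Vertex Set on Planar Digraphs in Subexponential Parameterized Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic $2^{O(\sqrt k\log k)}n^{O(1)}$-time algorithm that decides whether a planar digraph can be made acyclic by deleting at most $k$ vertices. It also finds a minimum-weight such set. The existence of a subexponential algorithm has been open since at least 2010. The best previous running times were $4.24^k n^{O(1)}$ (randomized) and $8.04^k n^{O(1)}$ (deterministic). Under the Exponential Time Hypothesis, our exponent is optimal up to the factor $\log k$.

## 1. Introduction

A *feedback vertex set* of a digraph $D$ is a set $S\subseteq V(D)$ such that $D-S$ is acyclic. Directed Feedback Vertex Set (DFVS) asks for one of size at most $k$.

### Previous results

Chen, Liu, Lu, O'Sullivan and Razgon [4] solved DFVS in time $2^{O(k\log k)}n^{O(1)}$. In 2010, Dorn, Fomin, Lokshtanov, Raman and Saurabh [6] named the existence of a subexponential algorithm on planar digraphs as one of "two famous open problems" in the area. Bonamy et al. [3] gave a $2^{O(\sqrt n)}$-time algorithm for planar digraphs, and raised the question of reaching $2^{O(k)}n^{O(1)}$ or $n^{O(\sqrt k)}$.

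Two results from 2026 form the state of the art on planar digraphs.

- Lokshtanov, Saurabh and Xue [13] gave a randomized $4.24^kn^{O(1)}$-time algorithm and a deterministic $8.04^kn^{O(1)}$-time algorithm.
- Sheng and Xiao [17] gave a kernel whose size and parameter are $O(k^{66}\log^2k)$.

### Our result

**Theorem 1.** *There is a deterministic algorithm that, given a planar digraph $D$, weights $w:V(D)\to\mathbb Z_{\ge0}$ and an integer $k$, finds a minimum-weight feedback vertex set among those of size at most $k$, or reports that there is none. Its running time is $2^{O(\sqrt k\log k)}$ times a polynomial in the input length.*

This answers the question in [6]. Since we may assume $k\le n$, it also gives the $n^{O(\sqrt k)}$ bound sought in [3].

Replacing each edge of a planar graph by two opposite arcs reduces Planar Vertex Cover to planar DFVS. Hence the Exponential Time Hypothesis excludes time $2^{o(\sqrt k)}n^{O(1)}$ (see [3]). Whether the factor $\log k$ can be removed remains open.

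### Method and credit

We start from the idea that Khazaliya, Kindermann, Liotta, Montecchiani and Simonov [8] used for $st$-planar edge completion. The budget bounds the number of sources and sinks of a plane acyclic digraph. Counting angles then bounds how often face boundaries change direction. The monotone stretches between these changes do not matter, so a face can be represented by a short *signature*.

We apply this idea to the planar dual of $D$. Deleting a vertex becomes buying a *hub* attached to the signature of a dual face, and the goal is to make the dual strongly connected.

Sections 2 and 3 carry out this translation. Their content is essentially known: the angle count is used for DFVS in [13, 17], the face bound and a dual formulation are in [17], and related arguments appear in [2]. We include short proofs.

Section 4 shrinks the dual instance to size $k^{O(1)}$ while keeping both planarity and the value of $k$. It adapts a splitting-off argument of Koana and Kumabe [10] and a standard sparsification by unique shortest paths [11].

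The main new step, in Sections 5–7, solves a dual instance with $\nu$ vertices in time $\nu^{O(\sqrt k)}$. The instance is a planar strongly connected Steiner subgraph problem. The algorithm of Chitnis et al. [5] for that problem has a factor exponential in the number of terminals, which here is bounded only by $O(k^3)$. We remove this dependence in two steps:

1. A solution has a certificate made of $O(k)$ disjoint objects, taken from a list of polynomial size. This is in the spirit of [5, 7].
2. A dynamic program that assembles such a certificate needs only $\nu^{O(\sqrt k)}$ subsets of the terminals.

Separating an unknown solution along its Voronoi diagram is an idea of Marx and Pilipczuk [15]. Restricting a dynamic program to few terminal subsets appears in [9, 16].

### Conventions and tools

A *solution* is a feedback vertex set of size at most $k$. It is *optimal* if it has minimum weight. *Strong* means strongly connected. Paths and cycles in digraphs are directed, and plane graphs are drawn on the sphere. Running times omit factors polynomial in the input length.

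Besides Euler's formula and planar duality, we use two standard facts.

**Fact A** (a consequence of the planar separator theorem [12]). *A planar graph on $q$ vertices has a rooted tree decomposition with $O(q)$ nodes, at most two children per node, and bags of size $O(\sqrt q)$.*

**Fact B** (Mader [14]; see also [1]). *Let $J$ be a loopless strong multidigraph with at least three vertices, and let $z$ have equal in-degree and out-degree. The arcs entering $z$ can be paired with the arcs leaving $z$ so that replacing each pair $xz,zy$ by $xy$ and deleting $z$ gives a strong multidigraph.*

## 2. Bounding the number of directed faces

A face of a connected plane digraph is *directed* if its boundary is a directed closed walk. Every solution contains a vertex of every directed face.

To *take* a vertex means to put it in the output, delete it, and decrease $k$ by one. We reject if $k$ becomes negative. Apply the following rules exhaustively, always using the first one that changes the instance.

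**Rule 1.** Take any vertex with a loop. Delete duplicate arcs, arcs on no cycle, and isolated vertices.

**Rule 2.** For distinct vertices $u,v$, consider these five properties of a weak component $C$ of $D-\{u,v\}$:

- $D[C\cup W]$ has a cycle, for $W=\emptyset$, $W=\{u\}$ and $W=\{v\}$ (three properties);
- there is a path from $u$ to $v$ with nonempty interior contained in $C$;
- there is such a path from $v$ to $u$.

For each property, mark $k+1$ components that have it, or all of them if there are fewer. Delete the unmarked components.

**Rule 3.** Every weak component of $D$ is now strong. Embed each one separately. Take a vertex that lies on more than $k(5k+7)$ directed faces, if there is one.

**Lemma 2.** *The rules run in polynomial time and preserve the existence of a solution. An optimal solution of the reduced instance, together with the taken vertices, is optimal for the input. If the reduced instance has a solution, it has at most $k^2(5k+7)$ directed faces.*

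*Proof.* Every application shrinks the digraph, and Rule 1 is clearly correct.

Let Rule 2 turn $D$ into $D'$. A solution of $D$ restricts to a solution of $D'$ of no greater weight. Conversely, let $S$ be a solution of $D'$, and suppose that $D-S$ has a cycle $Q$. Then $Q$ meets an unmarked component. Each property of an unmarked component is shared by $k+1$ marked components, and hence by a marked component disjoint from $S$.

If $W=V(Q)\cap\{u,v\}$ has at most one element, then $Q-W$ lies in one unmarked component. The corresponding property gives a cycle in $D'-S$. Otherwise $Q$ consists of a path from $u$ to $v$ and a path back. Whenever one of these runs through an unmarked component, reroute it through a marked component disjoint from $S$. This gives a closed walk in $D'-S$. Both cases are contradictions, so $S$ is a solution of $D$.

Now suppose that Rules 1 and 2 change nothing. We claim that distinct vertices $u,v$ share at most $5k+7$ faces. If they share $m\ge2$ faces, draw a curve from $u$ to $v$ in each. The curves cut the sphere into $m$ open regions. Each region meets the drawing, since otherwise its two bounding curves would lie in the same face. So each region contains a component of $D-\{u,v\}$ or an arc between $u$ and $v$. Thus $m\le5(k+1)+2$.

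Consequently, a vertex outside a solution lies on at most $k(5k+7)$ directed faces. This justifies Rule 3. When no rule applies, $k$ vertices meet at most $k^2(5k+7)$ directed faces. ∎

It remains to prove the following.

**Proposition 3.** *Let $D$ be a strong loopless plane digraph with at least two vertices and with $t$ directed faces, and let $k\ge1$. In time $(k+t)^{O(\sqrt k)}$ one can find an optimal solution or report that there is no solution.*

*Proof of Theorem 1 from Proposition 3.* Apply the rules, and reject if more than $k^2(5k+7)$ directed faces remain. Apply Proposition 3 to each component with each budget $1,\dots,k$. Then distribute the total budget among the components by the usual knapsack recurrence. Since $t=O(k^3)$, the time is $2^{O(\sqrt k\log k)}$. ∎

From now on, $D$ is as in Proposition 3.

## 3. Signatures and the dual network

A *corner* at $v$ is the angle between two arcs that are consecutive around $v$. It is *mixed* if one of the arcs enters $v$ and the other leaves $v$. Let $\sigma(v)$ be the number of mixed corners at $v$. This number is even and at least 2. Call $v$ *ordinary* if $\sigma(v)=2$, and *special* otherwise. The *signature* $\Sigma(v)$ is the set of faces that contain a mixed corner at $v$.

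**Lemma 4.** *There are at most $t$ special vertices, and their signatures have total size at most $4t$.*

*Proof.* Let $D$ have $n$ vertices, $m$ arcs and $f$ faces. There are $2m$ corners. Each face that is not directed has at least two corners that are not mixed. By Euler's formula,
$$\sum_v\sigma(v)\le 2m-2(f-t)=2n+2t-4 .$$
Hence $\sum_v(\sigma(v)-2)\le2t$. A special vertex satisfies $\sigma(v)-2\ge2$ and $\sigma(v)\le2(\sigma(v)-2)$. ∎

Let $H$ be the directed dual of $D$. Its vertices are the faces of $D$, and each arc of $D$ gives an arc from the face on its left to the face on its right. A cycle of $H$ would correspond to a directed cut of $D$, so $H$ is acyclic. Let $T$ be the set of sources and sinks of $H$, called *terminals*. These are exactly the directed faces of $D$, so $|T|=t\ge2$.

The duals of the arcs at $v$ form the boundary $B_v$ of a face of $H$. This boundary changes direction exactly at the mixed corners of $v$. So $B_v$ is a union of paths with ends in $\Sigma(v)$. If $v$ is ordinary, we can write $\Sigma(v)=\{v^-,v^+\}$, where $B_v$ consists of two paths from $v^-$ to $v^+$.

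Construct a planar digraph $N$ from $H$ as follows. For each $v\in V(D)$, place a new vertex in the face bounded by $B_v$. We call it a *hub* and also denote it by $v$. Join it by arcs in both directions to each element of $\Sigma(v)$. For a set $S$ of hubs, put $N_S=N[V(H)\cup S]$.

**Lemma 5.** *The following are equivalent:*

1. *$S$ is a feedback vertex set of $D$;*
2. *$N_S$ is strong;*
3. *$T$ lies in one strong component of $N_S$.*

*Proof.* Every vertex of $H$ lies on a path from a source to a sink, and every hub lies on a 2-cycle with a vertex of $H$. So (2) and (3) are equivalent.

Suppose that $D-S$ has a cycle $Q$. Every arc of $H$ that crosses $Q$ goes from its left side to its right side. All faces at a given vertex of $S$ lie on one side of $Q$. So $N_S$ has no path from a face on the right to a face on the left, and (2) fails.

Conversely, suppose that (2) fails. Then some nonempty proper vertex set of $N_S$ has no leaving arc. Its intersection $R$ with $V(H)$ is a nonempty proper subset of $V(H)$, because of the 2-cycles at hubs. Let $E_R$ be the set of arcs of $D$ that have a face of $R$ on exactly one side. This set is nonempty because $H$ is weakly connected.

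No arc of $H$ leaves $R$, so every arc of $E_R$ has $R$ on its right. Around any vertex of $D$, the arcs of $E_R$ therefore alternate between entering and leaving. Hence $E_R$ contains a cycle. For $v\in S$, all of $B_v$ lies in the strong component of $v$ in $N_S$, so no arc at $v$ belongs to $E_R$. The cycle thus avoids $S$, and (1) fails. ∎

## 4. A planar instance of size polynomial in $k$ and $t$

A *hub instance* consists of a loopless planar digraph $N$ without duplicate arcs, a set $Y\subseteq V(N)$ of hubs with nonnegative weights, a set $T\subseteq V(N)\setminus Y$ of at least two terminals, and an integer $k\ge1$. We require that:

- $H=N-Y$ is acyclic;
- every terminal has in-degree zero or out-degree zero in $H$;
- the reverse of every arc at a hub is also an arc of $N$.

A set $S\subseteq Y$ is *feasible* if $|S|\le k$ and $T$ lies in one strong component of $N_S=N[V(H)\cup S]$.

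By Lemma 5, the network of Section 3, with duplicate arcs removed, is a hub instance whose feasible sets are the solutions of $D$. We now shrink it.

**Lemma 6.** *In polynomial time one can find a set $Z\subseteq V(D)$ of size $O(k^2t^2)$ that contains an optimal solution whenever a solution exists.*

*Proof.* Let $K$ be the union of $T$ and the signatures of the special vertices. By Lemma 4, $|K|\le5t$.

Form $L$ from $H$ by adding, for every ordinary $v$, a *link* from $v^+$ to $v^-$ of weight $w(v)$. Arcs of $H$ have weight zero. For all $x,y\in K$ and $0\le j\le k$, store a minimum-weight walk in $L$ from $x$ to $y$ with at most $j$ links, if there is one. This is a shortest-path computation in $j+1$ layered copies of $H$. Let $Z$ consist of the special vertices and the vertices whose links occur in stored walks. Then $|Z|=O(k^2t^2)$.

Let $S$ be an optimal solution, with special part $S_1$ and ordinary part $S_2$. Let $J$ be the multidigraph on $V(H)$ consisting of the arcs of $H$, the links of $S_2$, and, for each $v\in S_1$, all arcs between distinct elements of $\Sigma(v)$. Call arcs of the last kind *fixed*. Their ends lie in $K$. Since $N_S$ is strong and $H$ has a path from $v^-$ to $v^+$ for each ordinary $v$, the multidigraph $J$ is strong.

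We eliminate the vertices outside $K$ one at a time, keeping the following invariant. The multidigraph $J$ is strong. Each arc that is not fixed represents a walk in $L$ with the same ends. These walks use only links of $S_2$, each at most once in total.

To eliminate $z\notin K$, note that $H$ has a path from a source to $z$ and a path from $z$ to a sink. That source and that sink lie in $K$, and the paths use no links. Add to $J$ enough arcs representing one of these paths to make the in-degree and out-degree of $z$ equal. Apply Fact B, let each new arc represent the concatenated walk, and discard loops. The invariant is preserved.

At the end, $J$ is a strong multidigraph on $K$. Replace each represented walk, say from $x$ to $y$ with $j$ links, by the stored walk for $(x,y,j)$. Let $S'$ consist of $S_1$ and the vertices whose links occur in the replacement walks. Then $S'\subseteq Z$, $|S'|\le|S|$ and $w(S')\le w(S)$. The set $K$ lies in one strong component of $N_{S'}$, so $S'$ is a solution by Lemma 5. ∎

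Given an acyclic digraph, number its arcs and give arc $i$ length $2^i$. If $y$ is reachable from $x$, there is a unique shortest path from $x$ to $y$. Call it *canonical*. Single vertices count as canonical paths, and subpaths of canonical paths are canonical.

If two canonical paths meet, their intersection is a path. Indeed, let $x$ and $y$ be their first and last common vertices in a topological order. Both paths then contain the canonical path from $x$ to $y$.

**Lemma 7.** *In polynomial time one can construct a hub instance with $(kt)^{O(1)}$ vertices, hub set $Z$, and the same weights and budget, whose feasible sets are exactly the solutions of $D$ contained in $Z$.*

*Proof.* Put $K'=T\cup\bigcup_{v\in Z}\Sigma(v)$, so that $|K'|\le5t+2|Z|$. Let $H'$ be the union of all canonical paths of $H$ with both ends in $K'$.

A vertex with two entering arcs in $H'$ is the first vertex of the intersection of two of these paths. A vertex with two leaving arcs is the last vertex of such an intersection. There are therefore at most $2|K'|^4$ vertices of these two kinds. Every other vertex of $H'-K'$ has in-degree and out-degree one. Suppress all those vertices, keep the hubs of $Z$ with their arcs, and remove duplicate arcs.

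The result is planar, since it arises from a subgraph of $N$ by suppressing vertices. Its non-hub part is acyclic, and terminals are still sources or sinks of that part. Reachability among the vertices of $K'$ in that part is the same as in $H$. Since $K'$ contains the terminals and all neighbours of the retained hubs, Lemma 5 gives the claim. ∎

By Lemmas 6 and 7, Proposition 3 follows from the next theorem, which the rest of the paper proves.

**Theorem 8.** *Given a hub instance with $\nu$ vertices, one can find a minimum-weight feasible set, or report that there is none, in time $\nu^{O(\sqrt k)}$.*

From now on, $N,Y,H,T$ refer to this hub instance. If $Y=\emptyset$, nothing is feasible. So we may assume $1\le k\le|Y|$, and in particular $\nu\ge3$.

## 5. Certificates with $O(k)$ objects

**Lemma 9.** *Let $M$ be a strong digraph and $S$ a nonempty vertex set such that $M-S$ is acyclic. Then $M$ has a strong subgraph $M'$ containing $S$ with $|E(M')|-|V(M')|\le2|S|-3$.*

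*Proof.* An *ear* of a strong subgraph $M_0$ is either a nontrivial path that shares exactly its two ends with $M_0$, or a cycle that shares exactly one vertex with $M_0$. Adding an ear keeps the subgraph strong and increases $|E|-|V|$ by one.

Start with a single vertex of $S$. It suffices to show that, while $S\not\subseteq V(M_0)$, we can gain a new vertex of $S$ by adding at most two ears.

Let $W$ consist of the vertices of $M_0$ and of all its ears. If $W$ contains a vertex of $S\setminus V(M_0)$, one ear suffices. Otherwise $W\ne V(M)$, so there is an arc $xy$ with $x\in W$ and $y\notin W$. Let $C$ be a cycle through this arc.

The cycle $C$ is disjoint from $M_0$, since otherwise $y$ would lie on an ear. Hence $x$ lies on an ear $P$ of $M_0$. Since $M-S$ is acyclic, $C$ contains a vertex $s\in S$. This vertex is outside $M_0$, and therefore outside $W$. As $C$ meets $M_0\cup P$, the vertex $s$ lies on an ear of $M_0\cup P$. ∎

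An *object* is a single hub or a canonical path of $H$. There are at most $\nu^2$ objects, and we also treat them as vertex sets. Write $O\to O'$ if $N$ has an arc from the last vertex of $O$ to the first vertex of $O'$.

A path object *covers* the terminals on it. A hub *covers* the terminals adjacent to it in $N$. Let $\operatorname{cov}(\cdot)$ denote the set of terminals covered by an object or a family of objects.

A *certificate* is a family $\mathcal Q$ of objects that includes between 1 and $k$ hubs, covers $T$, and is strong under the relation $\to$.

**Lemma 10.**

1. *The hubs of any certificate form a feasible set.*
2. *If a feasible set exists, there is a certificate of at most $12k$ pairwise disjoint objects whose hubs form a minimum-weight feasible set and cover $T$ by themselves.*

*Proof.* (1) Let $S$ be the set of hubs of the certificate. Either the certificate is a single hub, or it has a closed walk under $\to$ through all its objects. Such a walk expands to a closed walk in $N_S$ through all their vertices. In both cases these vertices lie in one strong component of $N_S$. Every terminal is one of them or lies on a 2-cycle with a hub of $S$.

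(2) Choose an inclusion-minimal set $S$ among the minimum-weight feasible sets. Then $S$ lies in the strong component of $N_S$ that contains $T$. Every terminal lies on a cycle of $N_S$ and is a source or sink of $H$. It is therefore adjacent to a hub of $S$. So $S$ covers $T$, and we are done if $|S|=1$.

Suppose $|S|\ge2$. Give the arcs of $H$ the lengths that define canonical paths, and give the arcs at hubs length one. Let $M$ be a strong subgraph of $N_S$ that contains $S$ and has minimum total length. By minimality and Lemma 9, $|E(M)|-|V(M)|\le2k$.

Call a vertex of $M$ *principal* if it lies in $S$ or has total degree at least three. All degrees are at least two, and $\sum_x(\deg_M x-2)\le4k$. So there are at most $5k$ principal vertices. They split $M$ into *threads*: paths or cycles that start and end at principal vertices and have no principal vertex in their interior. Suppressing a vertex of degree two preserves $|E|-|V|$, so there are at most $7k$ threads.

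The interior of a thread, if nonempty, is a path $P$ of $H$ whose vertices have in-degree and out-degree one in $M$. This path is canonical. Otherwise we could delete its arcs and inner vertices and add the canonical path with the same ends. The result would be a shorter strong subgraph containing $S$.

The principal vertices and the nonempty thread interiors are thus at most $12k$ disjoint objects. They are strong under $\to$, because contracting the thread interiors in $M$ gives a strong digraph. ∎

## 6. A small family of separating sets

The certificate in Lemma 10(2) has treewidth $O(\sqrt k)$. To assemble it along a tree decomposition, we also need to know which terminals each part must cover. This section lists enough candidate sets without knowing the certificate.

Let $G$ be a simple plane triangulation on $\nu$ vertices with edge lengths in $\{1,2\}$. Let $\mathcal O$ be a linearly ordered family of nonempty connected vertex sets.

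Consider a nonempty subfamily $\mathcal Q\subseteq\mathcal O$ of pairwise disjoint sets. Assign each vertex of $G$ to the nearest member of $\mathcal Q$, breaking ties by the order. The *cell* $V_O$ is the set of vertices assigned to $O$. It contains $O$. The *contact graph* of $\mathcal Q$ joins two members if some edge of $G$ joins them.

For a rooted tree decomposition of the contact graph with bags $X_a$, let $\mathcal Q_a$ be the union of the bags at $a$ and its descendants.

**Lemma 11.** *There is an absolute integer constant $c$ with the following property. Given $G$, $\mathcal O$ and $p\ge1$, one can compute in time $(\nu|\mathcal O|)^{O(\sqrt p)}$ a family $\mathcal U$ of subsets of $V(G)$, with $V(G)\in\mathcal U$, such that the following holds.*

*For every nonempty family $\mathcal Q\subseteq\mathcal O$ of at most $p$ pairwise disjoint sets, the contact graph has a rooted tree decomposition with at most $cp$ nodes, at most two children per node, and bags of size at most $c\sqrt p$, in which each node $a$ has a set $U_a\in\mathcal U$ satisfying*
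$$V_O\subseteq U_a\ \text{ for all } O\in\mathcal Q_a\setminus X_a,\qquad V_O\cap U_a=\emptyset\ \text{ for all } O\in\mathcal Q\setminus\mathcal Q_a. \tag{$*$}$$

*Proof.* **Step 1: the family $\mathcal U$.** For every $O\in\mathcal O$, fix a spanning tree $R_O$ of $G$ rooted at a vertex $r_O\in O$. Choose it so that it contains a spanning tree of $G[O]$, and so that the parent of each $x\notin O$ is the next vertex on a shortest path from $x$ to $O$.

We add edge sets modulo two. For $O,O'\in\mathcal O$, possibly equal, and an edge $xy$ of $G$, define the *connector*
$$W(O,x,y,O')=R_O[r_O,x]+\{xy\}+R_{O'}[y,r_{O'}],$$
where $R[u,v]$ is the edge set of the path between $u$ and $v$ in the tree $R$. There are at most $6\nu|\mathcal O|^2$ connectors. In a connector, only $r_O$ and $r_{O'}$ can have odd degree.

For a set $\Phi$ of faces of $G$, let $\partial\Phi$ be the set of edges that have a face of $\Phi$ on exactly one side. Let $V(\Phi)$ be the set of vertices incident with a face of $\Phi$. All degrees in $\partial\Phi$ are even. Define
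$$\mathcal U=\{V(\Phi):\ \partial\Phi\text{ is a sum of at most }c\sqrt p\text{ connectors}\}.$$

The dual of $G$ is connected. So a given edge set equals $\partial\Phi$ for at most two sets $\Phi$, and a search in the dual finds them. This gives the running time. The empty sum shows that $V(G)\in\mathcal U$.

Now fix $\mathcal Q$ and put $q=|\mathcal Q|$. If $q\le2$, use one bag containing all of $\mathcal Q$; then $(*)$ is vacuous. Assume $q\ge3$.

**Step 2: contracting the cells.** The cell $V_O$ is closed under taking parents in $R_O$. This is clear for vertices of $O$. Let $x\in V_O\setminus O$ have parent $x'$, and let $\ell$ be the length of $xx'$. Then
$$\operatorname{dist}(x,O)=\ell+\operatorname{dist}(x',O),\qquad \operatorname{dist}(x,O')\le\ell+\operatorname{dist}(x',O')\quad\text{for all }O'\in\mathcal Q.$$
If $x'$ preferred some $O'$ to $O$, then so would $x$. Hence $x'\in V_O$.

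It follows that $R_O$ induces a tree on $V_O$. These $q$ trees form a spanning forest $F$ of $G$. Each of them contains exactly one of the roots $r_O$ with $O\in\mathcal Q$.

Contract $F$ in the embedding, keeping loops and parallel edges. We obtain a connected plane multigraph with vertex set $\mathcal Q$. Its faces correspond bijectively to the faces of $G$ and have length at most three.

While some face has length one or two, delete an edge on its boundary. This edge is not a bridge: otherwise that boundary would consist of the bridge traversed twice, and the multigraph would have only two vertices. So the deletion preserves connectivity and merges two faces into one of length at most $2+3-2=3$.

The process ends with a connected plane multigraph $\Delta$ on $\mathcal Q$ whose faces all have length three. By Euler's formula it has $2q-4$ faces. Each face $f$ of $G$ has become part of a face $\pi(f)$ of $\Delta$, and
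$$\text{if } f \text{ is incident with a vertex of } V_O, \text{ then } \pi(f) \text{ is incident with } O. \tag{1}$$

**Step 3: the tree decomposition.** Let $I$ be the graph whose vertices are the vertices and faces of $\Delta$. Each face is adjacent in $I$ to its incident vertices and to the other faces with which it shares an edge. This graph is planar, since it arises from the dual of $\Delta$ by inserting a star in each dual face. It has fewer than $3q$ vertices.

Take a tree decomposition of $I$ from Fact A, with bags $\beta_a$. For $O\in\mathcal Q$, let $\operatorname{st}(O)$ consist of $O$ and its incident faces in $\Delta$. This set is connected in $I$. Put
$$X_a=\{O\in\mathcal Q:\ \operatorname{st}(O)\cap\beta_a\ne\emptyset\}.$$

Then $|X_a|\le3|\beta_a|$. The nodes $a$ with $O\in X_a$ form a subtree, because $\operatorname{st}(O)$ is connected. If $O$ and $O'$ are in contact, then by (1) they share a face of $\Delta$, so some $X_a$ contains both. Thus the sets $X_a$ form a tree decomposition of the contact graph. We choose $c$ large enough that there are at most $cp$ nodes and $3|\beta_a|\le c\sqrt p$ for all $a$.

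**Step 4: the sets $U_a$.** Fix a node $a$. Let $A$ be the set of vertices of $I$ that occur in bags below $a$ but not in $\beta_a$. Every neighbour of a vertex of $A$ lies in $A\cup\beta_a$. Put
$$\Phi=\{f:\pi(f)\in A\},\qquad U_a=V(\Phi).$$

Let $O\notin X_a$. The connected set $\operatorname{st}(O)$ avoids $\beta_a$. So it is contained in $A$ if $O\in\mathcal Q_a$, and is disjoint from $A$ otherwise. By (1), in the first case all faces of $G$ at vertices of $V_O$ lie in $\Phi$, and in the second case none do. This proves $(*)$.

It remains to show that $U_a\in\mathcal U$. An edge deleted in Step 2 has the same value of $\pi$ on both sides. So each edge of $\partial\Phi\setminus F$ is an edge of $\Delta$ between a face in $A$ and a face outside $A$. The latter face lies in $\beta_a$. Therefore
$$|\partial\Phi\setminus F|\le3|\beta_a|\le c\sqrt p.$$

For each edge $xy\in\partial\Phi\setminus F$, with $x\in V_O$ and $y\in V_{O'}$, take the connector $W(O,x,y,O')$. Its only edge outside $F$ is $xy$. Let $W$ be the sum of these connectors.

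Then $W+\partial\Phi\subseteq F$, and only the roots $r_O$ with $O\in\mathcal Q$ can have odd degree in $W+\partial\Phi$. A nonempty edge set in a tree has at least two vertices of odd degree, whereas each tree of $F$ contains just one such root. Hence $W=\partial\Phi$, and $U_a\in\mathcal U$. ∎

## 7. The dynamic program

We now prove Theorem 8.

### Setup

Extend the underlying simple graph of $N$ to a plane triangulation $G$ on the same vertices. Give length 1 to the edges of $N$ that join a hub to a terminal, and length 2 to all other edges of $G$. Apply Lemma 11 to the family $\mathcal O$ of all objects, with $p=12k$. This gives a family $\mathcal U$ of size $\nu^{O(\sqrt k)}$.

We run the following procedure once for each hub $\rho$.

A *token* is a triple $(O,i,j)$, where $O$ is an object and $0\le i,j<p$. It covers what $O$ covers. For a token set $\mathcal A$, let $\#(\mathcal A)$ be the number of its tokens whose object is a hub, and let $w(\mathcal A)$ be the sum of the hub weights over those tokens.

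The *root token* is $(\rho,0,0)$. A token $(O,i,j)\in\mathcal A$ is

- *fed in $\mathcal A$* if it is the root token, or some $(O',i',j')\in\mathcal A$ has $O'\to O$ and $i'<i$;
- *drained in $\mathcal A$* if it is the root token, or some $(O',i',j')\in\mathcal A$ has $O\to O'$ and $j'<j$.

### States and transitions

A *state* is a tuple $(X,P^-,P^+,U,h)$. Here $X$ is a set of at most $c\sqrt p$ tokens, $P^-,P^+\subseteq X$, $U\in\mathcal U$, and $0\le h\le k$. The sets $P^-$ and $P^+$ hold the tokens that may still need to be fed and drained. There are $\nu^{O(\sqrt k)}$ states.

There is one transition rule. Take zero, one or two states $(X_b,P_b^-,P_b^+,U_b,h_b)$ that have already been derived, with values $\omega_b$. For a state $(X,P^-,P^+,U,h)$, put $X^*=X\cup\bigcup_bX_b$. We may derive this state with value
$$\omega=\sum_b\omega_b+w(X^*\setminus X)$$
if the following conditions hold:

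- **(a)** every token of $X^*\setminus P^-$ is fed in $X^*$ or belongs to some $X_b\setminus P_b^-$;
- **(b)** every token of $X^*\setminus P^+$ is drained in $X^*$ or belongs to some $X_b\setminus P_b^+$;
- **(c)** $U\cap T\subseteq\operatorname{cov}(X^*)\cup\bigcup_bU_b$;
- **(d)** $h=\sum_bh_b+\#(X^*\setminus X)$.

Perform $cp+1$ rounds. In each round, apply the rule in all possible ways and keep the least value found for each state. This takes time $\nu^{O(\sqrt k)}$. The *final* states are those of the form $(\emptyset,\emptyset,\emptyset,V(G),h)$.

### Soundness

With each derived state of value $\omega$ we store a token set $\mathcal A\supseteq X$, defined by $\mathcal A=X\cup\bigcup_b\mathcal A_b$. We claim that:

- every token of $\mathcal A\setminus P^-$ is fed in $\mathcal A$, and every token of $\mathcal A\setminus P^+$ is drained in $\mathcal A$;
- $U\cap T\subseteq\operatorname{cov}(\mathcal A)$;
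- $\#(\mathcal A\setminus X)\le h$ and $w(\mathcal A\setminus X)\le\omega$.

We argue by induction. A token outside $X^*$ lies in some $\mathcal A_b\setminus X_b$, so it is already fed and drained. Conditions (a) and (b) handle the tokens of $X^*$. Condition (c) gives the covering claim. The two bounds follow from
$$\mathcal A\setminus X\subseteq(X^*\setminus X)\cup\bigcup_b(\mathcal A_b\setminus X_b).$$
This argument allows the stored sets, and their objects, to overlap.

For a final state, $\mathcal A$ covers $T$ and all its tokens are fed and drained. Passing from a token to one that feeds it decreases $i$, so repeating this ends at the root token. The same holds for draining and $j$. Thus $\rho$ is among the objects of $\mathcal A$, and each of these objects is reachable from $\rho$ and can reach $\rho$ under $\to$.

The objects of $\mathcal A$ therefore form a certificate. By Lemma 10(1), its hubs are a feasible set of weight at most $\omega$.

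### Completeness

Suppose that a feasible set exists. Let $\mathcal Q$ be the certificate from Lemma 10(2), and let $\rho$ be one of its hubs. Its cells satisfy
$$T\cap V_O\subseteq\operatorname{cov}(O)\qquad\text{for all }O\in\mathcal Q. \tag{2}$$

To see this, note that a terminal on an object of $\mathcal Q$ is assigned to that object and is covered by it. Any other terminal is at distance exactly 1 from the nearest object, because the hubs of $\mathcal Q$ cover $T$. By the choice of edge lengths, every object at distance 1 from that terminal is a hub that covers it.

Identify each $O\in\mathcal Q$ with the token $(O,i,j)$, where $i$ and $j$ are the distances from $\rho$ to $O$ and from $O$ to $\rho$ in $(\mathcal Q,\to)$. Every token is then fed and drained in $\mathcal Q$. Two objects related by $\to$ are adjacent in the contact graph.

Take the tree decomposition and the sets $U_a$ from Lemma 11. Add a new root above the old one, with empty bag and with the set $V(G)$. Property $(*)$ also holds at the new root.

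For each node $a$, let $P_a^-$ be the set of tokens of $X_a$ that are not fed in $\mathcal Q_a$. Let $P_a^+$ be the set of those not drained in $\mathcal Q_a$. Define the state
$$s_a=\bigl(X_a,\ P_a^-,\ P_a^+,\ U_a,\ \#(\mathcal Q_a\setminus X_a)\bigr).$$
We check that $s_a$ can be derived from the states $s_b$ of the children $b$ of $a$.

*Conditions (a) and (b).* Let $O\in X^*\setminus P_a^-$ be a token other than the root token. It is fed by some $O'\in\mathcal Q_a$. If $O\in X_a$, this holds by the definition of $P_a^-$. If $O\notin X_a$, it holds because all contact neighbours of $O$ lie in $\mathcal Q_a$.

If $O'\in X^*$, we are done. Otherwise $O'\in\mathcal Q_b\setminus X_b$ for some child $b$. A bag containing both $O$ and $O'$ then lies below $b$. Since $O\in X^*$ and the bags containing $O$ form a subtree, we get $O\in X_b$. Thus $O\in X_b\setminus P_b^-$. Condition (b) is symmetric.

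*Condition (c).* Let $\tau\in U_a\cap T$ lie in the cell $V_O$. By $(*)$, $O\in\mathcal Q_a$. If $O\in X^*$, then $\tau\in\operatorname{cov}(X^*)$ by (2). Otherwise $O\in\mathcal Q_b\setminus X_b$ for some child $b$, and $(*)$ gives $\tau\in U_b$.

*Condition (d) and the value.* The set $\mathcal Q_a\setminus X_a$ is the disjoint union of $X^*\setminus X_a$ and the sets $\mathcal Q_b\setminus X_b$. This gives (d). By induction it also shows that $s_a$ is derived with value at most $w(\mathcal Q_a\setminus X_a)$.

The tree has at most $cp+1$ nodes. So within $cp+1$ rounds, the final state at the new root is derived with value at most $w(\mathcal Q)$, which is the optimum.

### Output

The algorithm returns the hubs stored with a final state of least value, over all choices of $\rho$. If no final state is derived, it reports that there is no feasible set. Soundness and completeness show that this answer is correct. This proves Theorem 8, and with it Proposition 3 and Theorem 1. ∎

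## References

1. J. Bang-Jensen, G. Gutin. *Digraphs: Theory, Algorithms and Applications.* Springer.
2. S. Bessy, D. Gonçalves, A. Reinald, D. M. Thilikos. Plane strong connectivity augmentation. arXiv:2512.17904.
3. M. Bonamy, Ł. Kowalik, J. Nederlof, Mi. Pilipczuk, A. Socała, M. Wrochna. On Directed Feedback Vertex Set parameterized by treewidth. WG 2018; arXiv:1707.01470.
4. J. Chen, Y. Liu, S. Lu, B. O'Sullivan, I. Razgon. A fixed-parameter algorithm for the directed feedback vertex set problem. *J. ACM* 55(5), 2008.
5. R. Chitnis, A. E. Feldmann, M. Hajiaghayi, D. Marx. Tight bounds for planar strongly connected Steiner subgraph with fixed number of terminals (and extensions). *SIAM J. Comput.* 49(2), 2020.
6. F. Dorn, F. V. Fomin, D. Lokshtanov, V. Raman, S. Saurabh. Beyond bidimensionality: parameterized subexponential algorithms on directed graphs. STACS 2010; arXiv:1001.0821.
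7. J. Feldman, M. Ruhl. The directed Steiner network problem is tractable for a constant number of terminals. *SIAM J. Comput.* 36(2), 2006.
8. L. Khazaliya, P. Kindermann, G. Liotta, F. Montecchiani, K. Simonov. The $st$-planar edge completion problem is fixed-parameter tractable. arXiv:2309.15454.
9. P. N. Klein, D. Marx. A subexponential parameterized algorithm for Subset TSP on planar graphs. SODA 2014.
10. T. Koana, S. Kumabe. Single-exponential algorithms and a polynomial kernel for strong connectivity augmentation. arXiv:2609.11160.
11. R. Krauthgamer, H. L. Nguyen, T. Zondiner. Preserving terminal distances using minors. *SIAM J. Discrete Math.* 28(1), 2014.
12. R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.* 36(2), 1979.
13. D. Lokshtanov, S. Saurabh, J. Xue. Single-exponential algorithms for Directed Feedback Vertex Set on planar digraphs. arXiv:2609.32728.
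14. W. Mader. Konstruktion aller $n$-fach kantenzusammenhängenden Digraphen. *European J. Combin.* 3, 1982.
15. D. Marx, Mi. Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. ESA 2015.
16. D. Marx, Ma. Pilipczuk, Mi. Pilipczuk. On subexponential parameterized algorithms for Steiner Tree and Directed Subset TSP on planar graphs. FOCS 2018.
17. Z. Sheng, M. Xiao. A polynomial kernel for planar directed feedback vertex set. arXiv:2609.23669.
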